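\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz-cd}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\RU}{\mathrm{RU}}
\newcommand{\Ctwo}{{\mathrm{C}_2}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sma}{\wedge}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ext}{Ext}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
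\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{notn}[equation]{Notation}
\newtheorem{rmk}[equation]{Remark}

\title{Equivariant self-maps of every admissible periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical and equivariant periodicity theorems produce self-maps only after passing to an unspecified power. For a finite abelian $p$-group $A$, we determine exactly which degrees $V$ and exponents $k$ occur for a self-map $\Sigma^V X\to X$ of a finite $A$-spectrum acting as $v_n^k$ on given geometric fixed points. At the prime $2$, any periodicity data that can be realized after taking a power can be realized without one, on another spectrum of the same type. At odd primes a power dividing $p-1$ suffices. In particular, we find all mixed periodicities of $\Ctwo$-equivariant $v_{(n,m)}$-self-maps, and we show that periodicity $(1,1)$ occurs in every type. The main step attaches to each class $v$ in equivariant complex bordism a finite spectrum, supported precisely where $v$ is invariant, with a self-map inducing $v$.
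\end{abstract}

\maketitle

\section{Introduction}

By the periodicity theorem of Hopkins and Smith \cite{HS}, a finite $p$-local spectrum of type $n$ has a self-map inducing $v_n^k$ in Morava $K$-theory for some $k\geq 1$. The \emph{periodicity} $k$ governs the spacing of the resulting families in the stable stems, and the theorem gives no control over it. Examples of periodicity $1$ come from Smith--Toda complexes when $p$ is large compared with $n$ \cite{Ada,Smi,Tod,Ang,OAI}. At $p=2$ they were found at height $1$ by Davis and Mahowald \cite{DM} and at height $2$ by Bhattacharya and Egger \cite{BE}.

Bhattacharya, Guillou and Li \cite{BGL} took up this problem for $\Ctwo$-equivariant and $\R$-motivic spectra. They call a finite $\Ctwo$-spectrum $X$ \emph{of type $(n,m)$} when its underlying spectrum $\Phi^eX$ has type $n$ and its geometric fixed points $\Phi^{\Ctwo}X$ have type $m$. This forces $n\leq m+1$ \cite{BS}. A \emph{$v_{(n,m)}$-self-map of mixed periodicity $(i,j)$} restricts to a $v_n$-self-map of periodicity $i$ on the former and to a $v_m$-self-map of periodicity $j$ on the latter. They built a self-map with underlying periodicity $1$ at height $1$, nilpotent on fixed points, and they raised the general existence question. Behrens and Carlisle \cite{BC} formulated that question for abelian groups.

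Burklund, Hausmann, Levy and Meier \cite{BHLM} have recently given an asymptotic answer for all finite groups. Under explicit numerical conditions on a virtual representation $V$, a finite spectrum of the appropriate type has a central periodic self-map of degree $mV$ for some $m\geq1$. In this paper we give the exact answer for abelian $p$-groups, when the spectrum is allowed to vary within its type.

Everything is localized at $p$, and finite means compact. We put $K(0)=H\Q$, $K(\infty)=H\F_p$ and $v_0=p$. Dimensions of representations are complex dimensions.

\begin{defn}
Let $A$ be a compact abelian Lie group. A \emph{point} is a pair $x=(B,n)$, with $B\leq A$ closed and $0\leq n\leq\infty$. We write $K(x)_*X=K(n)_*\Phi^BX$. The \emph{support} $\supp X$ of a finite $A$-spectrum is the set of points with $K(x)_*X\neq0$.
\end{defn}

Suppose that $A$ is a finite abelian $p$-group. By \cite{BHN}, the supports of finite $A$-spectra are exactly the finite unions of the sets
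\begin{equation}\label{eq:closure}
\cl(B,n)=\{(B',n') : B'\leq B,\ n'\geq n+\rk(B/B')\},\qquad n<\infty,
\end{equation}
where $\rk$ is the minimal number of generators.

\begin{defn}
Let $V\in\RU(A)$. A self-map $f\colon\Sigma^VX\to X$ is \emph{scalar} if, for each $x=(B,n)$ in $\supp X$, the map $K(x)_*f$ is multiplication by an element $\lambda(x)\in K(n)_{2\dim V^B}$. We call $V$ the \emph{degree} of $f$ and the function $\lambda$ its \emph{symbol}.
\end{defn}

\begin{eg}
For a character $\chi$, the inclusion $a_\chi\colon S^0\to S^\chi$ gives a scalar self-map of the sphere of degree $-\chi$. Its symbol at $(B,n)$ is $0$ if $\chi$ is trivial on $B$, and is $1$ otherwise.
\end{eg}

\begin{eg}
Let $A$ be finite. If every $\Phi^Bf$ is either nilpotent or a $v_n$-self-map in the sense of \cite{HS}, then some iterate of $f$ is scalar.
\end{eg}

\begin{notn}\label{notn:ell}
Let $B$ be a finite abelian $p$-group with character group $B^*$, and let $0\le n<\infty$. Let $V\in\RU(B)$ and $k\in\Z$ satisfy $\dim V^B=k(p^n-1)$. For a cyclic subgroup $\Gamma\leq B^*$, let $V_\Gamma$ be the total multiplicity in $V$ of the characters which generate $\Gamma$. Define integers $\ell_\Gamma=\ell_\Gamma(V,k)$ recursively by
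\[
\ell_\Gamma=
\begin{cases}
k & \text{if }|\Gamma|=1,\\
(p-1)p^nk-V_\Gamma & \text{if }|\Gamma|=p,\\
p^{n+1}\ell_{\Gamma^p}-V_\Gamma & \text{if }|\Gamma|>p.
\end{cases}
\]
Write $B_\Gamma\leq B$ for the common kernel of the characters in $\Gamma$. For $\Gamma\neq 1$, the number $\ell_\Gamma$ is the number $l_B(B_\Gamma)$ of \cite[Theorem 1.10]{BHLM}.
\end{notn}

Our main results are the following two theorems.

\begin{thm}\label{main1}
Let $A$ be a finite abelian $p$-group, $B\leq A$ and $0\leq n<\infty$. Let $V\in\RU(A)$ and $k\in\Z$ satisfy $\dim V^B=k(p^n-1)$. The following are equivalent.
\begin{enumerate}[(i)]
\item Some finite $A$-spectrum $X$ with $K(n)_*\Phi^BX\neq0$ has a self-map of degree $V$ which acts on $K(n)_*\Phi^BX$ as $v_n^k$.
\item We have $\ell_\Gamma(V|_B,k)\geq0$ for every cyclic subgroup $\Gamma\leq B^*$.
\item Some finite $A$-spectrum with support $\cl(B,n)$ has a scalar self-map of degree $V$ whose symbol at $(B,n)$ is $v_n^k$.
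\end{enumerate}
The symbol in \textup{(iii)} is unique, and it is nonzero at $(B_\Gamma,n+1)$ if and only if $\ell_\Gamma=0$.
\end{thm}

No power is taken in (iii), and no centrality is assumed in (i). For arbitrary supports we obtain:

\begin{thm}\label{main2}
Let $A$ be a finite abelian $p$-group, let $S$ be the support of a finite $A$-spectrum, and let $V\in\RU(A)$. Let $\lambda$ assign an element of $K(n)_{2\dim V^B}$ to each $(B,n)\in S$. Suppose that, for some $m\geq1$, a finite $A$-spectrum with support $S$ has a scalar self-map of degree $mV$ and symbol $\lambda^m$. Then the same holds with $m$ replaced by $\gcd(m,p-1)$. In particular, it holds with $m=1$ if $p=2$ or if $m$ is a power of $p$.
\end{thm}

For $A=\Ctwo$ we can list the mixed periodicities.

\begin{thm}\label{main3}
Let $0\leq n\leq m+1$ with $0\le m<\infty$, and let $i,j\geq1$. There is a finite $2$-local $\Ctwo$-spectrum of type $(n,m)$ with a $v_{(n,m)}$-self-map of mixed periodicity $(i,j)$ if and only if either
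\begin{enumerate}[(a)]
\item $n=m+1$ and $i=j$, or
\item $n\leq m$ and $i(2^n-1)<j(2^{m+1}-1)$.
\end{enumerate}
In particular, mixed periodicity $(1,1)$ occurs in every type.
\end{thm}

The next result removes the unspecified exponent from \cite[Examples 1.11 and 9.6]{BHLM}. Let $\rho$ denote the complex regular representation.

\begin{thm}\label{main4}
Let $A$ be an elementary abelian $p$-group and let $0\le n<\infty$. There is a finite $A$-spectrum $X$ with a self-map
\[
f\colon \Sigma^{p^n\rho-\C}X\longrightarrow X
\]
such that, for every $B\leq A$, the spectrum $\Phi^BX$ has type $n+\rk(A/B)$ and $\Phi^Bf$ is a $v_{n+\rk(A/B)}$-self-map of periodicity $1$.
\end{thm}

The trivial group is allowed here, which gives $v_n$-self-maps of periodicity $1$ at every prime and every height.

\begin{rmk}
Betti realization from $\R$-motivic spectra to $\Ctwo$-spectra has a symmetric monoidal section \cite{HO}. The self-maps of Theorem~\ref{main3} therefore lift to compact $\R$-motivic spectra. These lifts need not be cellular, and their suspension coordinates need not be spheres $S^{s,w}$. So there is no conflict with the nonexistence theorems for $v_{(1,0)}$-self-maps in \cite{BGL}.
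\end{rmk}

Two questions remain open. Our complexes are very large, and we do not find the least periodicity on a prescribed complex. We also do not treat nonabelian groups, for which the proof of Lemma~\ref{lem:approx} breaks down.

\subsection{Outline of our method}

Let $\MU_A$ be tom Dieck's homotopical bordism spectrum \cite{tD}. We say that $v\in\pi_V^A\MU_A$ is \emph{invariant at $x=(B,n)$, with value $\lambda\in K(n)_*$,} if the Hurewicz image of $\Phi^Bv$ in $K(x)_*\MU_A$ is $\lambda\cdot1$. All of our self-maps come from the following realization theorem.

\begin{thm}\label{thm:realize}
Let $A$ be a compact abelian Lie group, $V\in\RU(A)$ and $v\in\pi^A_V\MU_A$. There is a finite $A$-spectrum $X_v$ with a scalar self-map $f_v\colon\Sigma^VX_v\to X_v$ such that
\begin{enumerate}
\item $\supp X_v$ is the set of points at which $v$ is invariant, and
\item the symbol of $f_v$ at each such point is the value of $v$.
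\end{enumerate}
\end{thm}

We lift $1$ and $v$ to classes $a$ and $b$ in a finite approximation $H$ of $\MU_A$ with $r$ even cells. We then adjoin a variable $t$ of degree $V$ and form the cone $\cQ$ of $b-ta$. In Morava $K$-theory, $\cQ$ is a family of complexes over the affine line. Its fibers have rank $r-1$, except where $b=ta$. An idempotent of J.~H.~Smith \cite[Appendix C]{Rav} gives a summand of a tensor power of $\cQ$ which kills precisely the fibers of rank $r-1$. What remains is a finite spectrum on which $t$ acts as $b/a$.

This use of Smith's idempotent is modeled on \cite{BGL}, where the idempotent with $r=2$ is applied to the question mark complex. That complex is dual to the cone of $v_1\colon S^2\to \mathrm{C}(\eta)$. In \cite{BGL} the idempotent produces the cohomology of the cofiber of the self-map, and the map is then found with the Adams spectral sequence. Here the variable $t$ produces the map directly. The price is that $t$ generates only an associative ring spectrum, so the permutations of the tensor factors have to be constructed.

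The bordism classes to which we apply Theorem~\ref{thm:realize} are variants of the classes $\mathbf v_n$ of Hausmann and Meier \cite{HM}. The classes $\mathbf v_n$ are used in \cite[Section 6]{BHLM} to describe invariant elements. Our proofs do not use the results of \cite{BHLM}.

\subsection*{Organization of the paper}
Section~\ref{sec:criteria} contains the linear algebra of Smith's idempotent and an obstruction to permuting tensor factors. Section~\ref{sec:realize} proves Theorem~\ref{thm:realize}. Section~\ref{sec:selfmaps} constructs the bordism classes, and proves Theorem~\ref{main4} and the existence half of Theorem~\ref{main1}. Section~\ref{sec:nonexist} shows that no other periodicities occur, and completes the proofs of Theorems~\ref{main1}, \ref{main2} and \ref{main3}.

\section{Smith's idempotent and a symmetry criterion}\label{sec:criteria}

\subsection{The idempotent}

The next lemma is due to Smith; see \cite[Theorem C.1.5]{Rav}.

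\begin{lem}\label{lem:smith}
Let $r\geq1$ and $N=(p-1)r(r+1)/2$. There is an idempotent $\be\in\Z_{(p)}[\Sigma_N]$ such that the free module $\be\cdot(\Z_{(p)}^d)^{\otimes N}$ is nonzero if and only if $d\geq r$.
\end{lem}

\begin{proof}
Consider the partition with rows of lengths $(p-1)r,\dots,2(p-1),p-1$. A box with leg length $u$ has hook length $p(u+1)-w$ for some $1\leq w\leq p-1$. The Young symmetrizer divided by the product of the hook lengths is therefore an idempotent over $\Z_{(p)}$. Rationally its image is the Schur functor of a partition with $r$ rows.
\end{proof}

Let $\Lambda$ be an evenly graded commutative $\Z_{(p)}$-algebra. Let $s\colon P_1\to P_0$ be a map of evenly graded free $\Lambda$-modules of ranks $1$ and $r$. Regard $s$ as a chain complex in degrees $1$ and $0$, and put
\[
F(s)=\be\cdot(P_1\xrightarrow{s}P_0)^{\otimes_\Lambda N}.
\]
This is a bounded complex of free modules, and its formation commutes with base change.

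\begin{prop}\label{prop:pencil}
Let $K_*$ be an evenly graded field over $\Z_{(p)}$. Let $\alpha\neq0$ and $\beta$ be homogeneous elements of an evenly graded $K_*$-module of rank $r$. Put $\Lambda=K_*[t]$ with $|t|=|\beta|-|\alpha|$.
\begin{enumerate}
\item If $\beta\notin K_*\alpha$, then $F(\beta-t\alpha)$ is acyclic.
\item If $\beta=\lambda\alpha$, then $F(\beta-t\alpha)$ is not acyclic, but it becomes acyclic after inverting $t-\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $s$ is the inclusion of a summand with free complement of rank $r-1$. Then $(P_1\to P_0)^{\otimes N}$ is $\Sigma_N$-equivariantly the sum of $(\operatorname{coker}s)^{\otimes N}$ and an acyclic complex. So $F(s)$ is acyclic by Lemma~\ref{lem:smith}. This applies in case (1), and it applies in case (2) after inverting $t-\lambda$.

In case (2) the map $\beta-t\alpha$ is zero modulo $t-\lambda$. Thus $F(\beta-t\alpha)/(t-\lambda)$ has zero differential, and its degree $0$ term is nonzero by Lemma~\ref{lem:smith}. A bounded acyclic complex of free modules stays acyclic after base change, so $F(\beta-t\alpha)$ is not acyclic.
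\end{proof}

\subsection{Permuting the factors of a cone}

Let $\cC$ be a presentably symmetric monoidal stable $\infty$-category, and let $R$ be an associative algebra in $\cC$. Let $\cB$ be the category of $R$-bimodules. It is a $\cC$-linear monoidal category under $\otimes_R$; see \cite[Sections 4.4 and 4.8]{Lur}. In particular, each $P\in\cC$ gives a bimodule $P\otimes R$, and these bimodules are central in $\cB$.

For $P,H\in\cC$ and a map $s\colon P\otimes R\to H\otimes R$ in $\cB$, consider the commutative square $s\otimes_Rs$:
\[
\begin{tikzcd}
P\otimes P\otimes R \rar["s\otimes 1"]\dar["1\otimes s"'] & H\otimes P\otimes R\dar["1\otimes s"]\\
P\otimes H\otimes R \rar["s\otimes 1"'] & H\otimes H\otimes R.
\end{tikzcd}
\]
The symmetry of $\cC$ identifies the vertices of this square with those of its transpose. Centrality extends the identification to the four edges. The two homotopies which fill the square and its transpose then differ by a class
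\[
\omega(s)\in\pi_1\map_{\cB}(P\otimes P\otimes R,\ H\otimes H\otimes R).
\]
This class depends only on the homotopy class of $s$. By construction it is natural for maps $H\to H'$ in $\cC$, and for $\cC$-linear exact monoidal functors out of $\cB$.

Let $\cQ$ be the cofiber of $s$. We give it the two-step \emph{cell filtration}, with quotients $H\otimes R$ and $\Sigma P\otimes R$. Its tensor powers over $R$ inherit cell filtrations. The associated graded object of $\cQ^{\otimes N}$ is $(H\oplus\Sigma P)^{\otimes N}\otimes R$.

\begin{prop}\label{prop:symmetry}
\begin{enumerate}
\item If $R$ is commutative and $s$ comes from a map of $R$-modules, then $\omega(s)=0$.
\item Suppose that $\cC$ is $p$-local and that $\omega(s)=0$. Then the filtered bimodule $\cQ^{\otimes N}$ has a retract whose associated graded object is the summand $\be\big((H\oplus\Sigma P)^{\otimes N}\big)\otimes R$.
\end{enumerate}
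\end{prop}

\begin{proof}
(1) The square is formed in the symmetric monoidal category of $R$-modules. The symmetry of that category identifies the whole square with its transpose.

(2) Since $\omega(s)=0$, the identification of the boundaries extends to an equivalence of squares. On total cofibers it gives a filtered self-map of $\cQ\otimes_R\cQ$, which induces the symmetry of $(H\oplus\Sigma P)^{\otimes2}$ on the associated graded object. Tensoring with identity maps lifts each adjacent transposition to a filtered self-map of $\cQ^{\otimes N}$.

Write $\be$ as a $\Z_{(p)}$-linear combination of words in adjacent transpositions. The same combination of the lifts is a filtered self-map $\epsilon$ inducing $\be$. The map $\epsilon^2-\epsilon$ is null on each quotient of a finite filtration, so it is nilpotent. Hence some polynomial in $\epsilon$ is a homotopy idempotent inducing $\be$. Its telescope is the required retract.
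\end{proof}

Note that the lifts are not required to satisfy the relations of $\Sigma_N$.

\section{A realization of invariant classes}\label{sec:realize}

In this section $A$ is a compact abelian Lie group, and we prove Theorem~\ref{thm:realize}. We use the following standard facts.
\begin{itemize}
\item The spectrum $\MU_A$ has Thom isomorphisms for complex representations. For $B\le A$, the ring $\pi_*\Phi^B\MU_A$ is obtained from $\MU_*$ by adjoining polynomial and Laurent polynomial generators \cite{tD}. The Laurent generators are the Euler classes of the nontrivial characters of $B$.
\item The ring $\pi^A_*\MU_A$ is concentrated in even degrees \cite{Com}.
\item The periodic spectrum $E=\bigvee_{j\in\Z}\Sigma^{2j}\MU_A$ is a commutative ring $A$-spectrum \cite[Section 6.1]{Sch}.
\end{itemize}

\subsection{The spectrum $X_v$}

\begin{lem}\label{lem:approx}
The spectrum $E$ is a filtered colimit of finite $A$-spectra $H$ with the following properties.
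\begin{enumerate}
\item There is an integer $r$ such that every $\Phi^BH$ has a cell structure with exactly $r$ cells, all of even dimension.
\item The map $K(x)_*H\to K(x)_*E$ is injective at every point $x$.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to treat $\MU_A$ and then take finite wedges of even suspensions. The spectrum $\MU_A$ is the colimit of the Thom spectra
\[
S^{-U}\sma \Gr_u(U\oplus U)^{\gamma},\qquad u=\dim U,
\]
where $U$ runs over the finite-dimensional subrepresentations of a complete complex universe and $\gamma$ is the tautological bundle.

Decompose $U$ into isotypic summands $U_\chi$ for $B$. Since $B$ is abelian, the $B$-fixed space of the Grassmannian is the disjoint union of the products $\prod_\chi\Gr_{u_\chi}(U_\chi\oplus U_\chi)$ with $\sum u_\chi=u$. These have $\binom{2u}{u}$ Schubert cells in total, which proves (1). When $U$ is enlarged, distinct components map to distinct components, and each maps by the inclusion of a union of Schubert cells. This proves (2).
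\end{proof}

Choose $H$ large enough that the unit and the class $v$ lift to maps
\[
a\colon S^0\to H,\qquad b\colon S^V\to H.
\]

To prove finiteness later on, we keep track of the degree in $t$. Let $\cC$ be the category of $\Z$-indexed increasing filtrations of $p$-local $A$-spectra, with Day convolution. We call its index the \emph{weight}. For an $A$-spectrum $Y$, let $Y\langle j\rangle$ be equal to $Y$ in weights $\geq j$ and zero below. We abbreviate $Y\langle0\rangle$ to $Y$. Put
\[
L=S^V\langle1\rangle,\qquad R=\bigoplus_{j\geq0}L^{\otimes j},
\]
so that $R$ is the free associative algebra on $L$. The standard resolution $R\otimes L\otimes R\to R\otimes R\to R$ gives a fiber sequence
\begin{equation}\label{eq:bimod}
\map_{\cB}(P\otimes R,Y)\longrightarrow\map_{\cC}(P,Y)\longrightarrow\map_{\cC}(P\otimes L,Y)
\end{equation}
for $P\in\cC$ and $Y\in\cB$. The second map is the commutator with $L$.

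Since $V$ is complex, the symmetry of $L\otimes L$ is homotopic to the identity. By \eqref{eq:bimod}, the inclusion $L\to R$ therefore extends to a bimodule map $t\colon L\otimes R\to R$. Fix such an extension. Regard $b$ as a map $L\to H$, and define
\[
s=b\otimes R-a\otimes t\colon L\otimes R\longrightarrow H\otimes R.
\]

\begin{lem}\label{lem:omega}
If $H$ is sufficiently large, then $\omega(s)=0$.
\end{lem}

\begin{proof}
We first change base to $E$. The Thom isomorphism and periodicity give an equivalence of $E$-modules $E\otimes L\simeq E\langle1\rangle$. So $E\otimes R$ is equivalent, as an associative $E$-algebra, to the commutative monoid algebra $\bigoplus_{j\geq0}E\langle j\rangle$. Evenness gives
\[
\pi_1\map_{\cC}(L\otimes L,E\otimes R)\cong\bigoplus_{j=0}^2\pi_1^A\big(E\sma S^{(j-2)V}\big)=0.
\]
By the $E$-linear version of \eqref{eq:bimod}, the bimodule map $E\otimes t$ is thus determined up to homotopy by its restriction to $L$. Hence it comes from a map of modules over the commutative algebra $E\otimes R$, and so does $E\otimes s$. Proposition~\ref{prop:symmetry}(1) gives $\omega(E\otimes s)=0$.

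By naturality, $\omega(s)$ is killed by the unit map $H\otimes H\to E\otimes H\otimes H$. The map $H\otimes H\to E\otimes E$ factors through this one, using the multiplication of $E$. So $\omega(s)$ maps to zero in
\[
\pi_1\map_{\cB}(L\otimes L\otimes R,\ E\otimes E\otimes R).
\]
The bimodule $L\otimes L\otimes R$ is compact by \eqref{eq:bimod}. Therefore $\omega(s)$ vanishes at a finite stage of the colimit in Lemma~\ref{lem:approx}.
\end{proof}

Fix such an $H$, with $r$ as in Lemma~\ref{lem:approx}, and take $N$ and $\be$ from Lemma~\ref{lem:smith}. Let $M$ be the retract of $\cQ^{\otimes N}$ given by Proposition~\ref{prop:symmetry}(2). Write $M_j$ for its stage of weight $j$, and define
\[
X_v=\operatorname*{colim}_jM_j.
\]
The left action of $L\subset R$ defines $f_v\colon\Sigma^VX_v\to X_v$.

Now fix a point $x=(B,n)$, and write $K=K(n)$. In $K(x)$-homology we forget weights by taking the colimit, unless we say otherwise. Then $K(x)_*R=K_*[t]=\Lambda$, where $|t|=2\dim V^B$. Let $\alpha,\beta\in K(x)_*H$ be the Hurewicz images of $a$ and $b$. We have $\alpha\neq0$, since it maps to the unit of the nonzero ring $K(x)_*E$. By Lemma~\ref{lem:approx}(2),
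\begin{equation}\label{eq:invariant}
v\text{ is invariant at $x$ with value }\lambda\iff\beta=\lambda\alpha.
\end{equation}

The cell filtration gives a spectral sequence of $\Lambda$-modules, with finitely many columns, converging to $K(x)_*\cQ^{\otimes N}$. Its $E^1$-page with the differential $d^1$ is the $N$th tensor power of the complex $\beta-t\alpha$. Permutations act on this page in the usual way. This holds even at $p=2$, where $K$ need not be homotopy commutative. Indeed, the filtration quotients have free $\MU$-homology, so their $K$-homology is obtained from it by base change. The retract $M$ therefore has a spectral sequence
\begin{equation}\label{eq:ss}
E^2=H_*\big(F(\beta-t\alpha)\big)\Longrightarrow K(x)_*X_v.
\end{equation}

\subsection{$X_v$ is finite}

\begin{lem}\label{lem:finite}
The $A$-spectrum $X_v$ is finite.
\end{lem}

\begin{proof}
Each weight stage of $\cQ^{\otimes N}$ is finite, so each $M_j$ is finite. It suffices to show that $M_j/M_{j-1}\simeq0$ for $j\geq N$.

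Take $x=(B,\infty)$, and apply the cell filtration to the weight graded object $\bigoplus_jM_j/M_{j-1}$. The map $b\colon S^V\langle1\rangle\to H\langle0\rangle$ is zero on weight graded objects. So the $E^1$-page is now $F(-t\alpha)$, with $t$ of weight $1$. This complex is free over $\F_p[t]$ on generators of weight at most $N$. In weights $j\geq N$ it agrees with $F(-t\alpha)[t^{-1}]$, which is acyclic by Proposition~\ref{prop:pencil}(2).

Thus, for $j\ge N$ and every $B$, the finite $p$-local spectrum $\Phi^B(M_j/M_{j-1})$ has trivial mod $p$ homology and is contractible. Geometric fixed points are jointly conservative, so $M_j/M_{j-1}\simeq0$.
\end{proof}

\subsection{The Morava $K$-theory of $X_v$}

Suppose that $\beta=\lambda\alpha$. The spectral sequence \eqref{eq:ss} shows that a power of $t-\lambda$ kills $K(x)_*X_v$. We need the first power to do so.

\begin{lem}\label{lem:split}
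If $\beta=\lambda\alpha$, then $K(x)_*\cQ^{\otimes N}$ is a finite sum of shifts of $\Lambda$ and $\Lambda/(t-\lambda)$. Moreover, its spectral sequence collapses at $E^2$.
\end{lem}

\begin{proof}
Choose an associative ring structure on $K$ \cite{Rob}, and put $K[t]=K\sma\Phi^BR$. Its homotopy ring $\Lambda$ has graded global dimension $1$. So a $K[t]$-module is determined by its homotopy groups. A map between modules with even homotopy is also determined by its effect on homotopy, because the $\Ext^1$ term of the universal coefficient sequence vanishes by parity. Let $K_\lambda$ be the module with homotopy $\Lambda/(t-\lambda)$.

Tensoring with the bimodule $\Phi^B\cQ$ is an exact endofunctor $\Theta$ of left $K[t]$-modules, and $K\sma\Phi^B\cQ^{\otimes N}\simeq\Theta^NK[t]$. The module $\Theta Y$ is the cofiber of a map
\[
\Phi^BS^V\sma Y\longrightarrow\Phi^BH\sma Y
\]
which induces $\alpha\otimes(\lambda-t)$ on homotopy. For $Y=K[t]$ this map is injective on homotopy. For $Y=K_\lambda$ it is zero on homotopy, hence null. Up to even suspensions of the summands, we get
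\[
\Theta K[t]\simeq K[t]^{\oplus (r-1)}\oplus K_\lambda,\qquad
\Theta K_\lambda\simeq K_\lambda^{\oplus r}\oplus\Sigma K_\lambda.
\]
The first claim follows by induction.

Tensoring with the complex $\beta-t\alpha$ obeys the same two formulas in the derived category of $\Lambda$. Hence the torsion submodules of the $E^2$-page and of the abutment have the same finite dimension over $K_*$. In positive filtration the $E^2$-page is all torsion. A nonzero later differential would therefore make the torsion of $E^\infty$ strictly smaller than that of $E^2$. But the torsion of the abutment is no larger than that of $E^\infty$, so there is no such differential.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
The spectrum $X_v$ is finite by Lemma~\ref{lem:finite}. If $v$ is not invariant at $x$, then $K(x)_*X_v=0$ by \eqref{eq:invariant}, \eqref{eq:ss} and Proposition~\ref{prop:pencil}(1).

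Suppose that $v$ is invariant at $x$ with value $\lambda$. The spectral sequence \eqref{eq:ss} is a retract of the one in Lemma~\ref{lem:split}, so it collapses. By Proposition~\ref{prop:pencil}(2), $K(x)_*X_v$ is a nonzero torsion $\Lambda$-module. It is a submodule of $K(x)_*\cQ^{\otimes N}$, whose torsion is killed by $t-\lambda$. Since $f_v$ induces multiplication by $t$, it acts as $\lambda$.
\end{proof}

\section{Equivariant $v_n$-self-maps}\label{sec:selfmaps}

From now on $A$ is a finite abelian $p$-group. We begin with a consequence of the description \eqref{eq:closure} of supports.

\begin{lem}\label{lem:rigid}
Let $x$ be a point of finite height, and let $y\in\cl(x)$.
\begin{enumerate}
\item If a map of finite $A$-spectra is a $K(y)$-isomorphism, then it is a $K(x)$-isomorphism.
\item Let $f$ and $f'$ be scalar self-maps of the same degree, on finite $A$-spectra whose supports contain $x$. If their symbols agree at $x$, then they agree at $y$.
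\item If $v\in\pi_V^A\MU_A$ is invariant at $x$, then it is invariant at $y$. If its value at $x$ is zero, then so is its value at $y$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the support of the cofiber omits $y$, so it omits $x$. For (2), the scalar map $f\sma1-1\sma f'$ is not a $K(x)$-isomorphism. By (1) its symbol at $y$ is zero. For (3), the support of $X_v$ contains $x$ and hence $y$. Now apply (2) to $f_v$ and the zero map.
\end{proof}

Let $v_n\in\MU_*$ be the coefficient of $\xi^{p^n}$ in the $p$-series $[p](\xi)$, and let $I_n=(v_0,\dots,v_{n-1})$. For $n<\infty$, the Hurewicz map $\MU_*\to K(n)_*\MU$ has kernel $I_n$ and sends $v_n$ to $v_n\cdot1$. Put
\[
D(B,n)=\pi_*\Phi^B\MU_A/I_n.
\]
This ring is a domain, and it is free over $\MU_*/I_n$. So a class $v$ has value zero at $(B,n)$ if and only if $\Phi^Bv=0$ in $D(B,n)$. If $\Phi^Bv=v_n^k$ in $D(B,n)$, then $v$ has value $v_n^k$.

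\subsection{The lattice of degrees}

Fix $B$ and $n<\infty$, and work with $B$-spectra. Put
\[
\cM=\{(V,k)\in\RU(B)\times\Z : \dim V^B=k(p^n-1)\}.
\]
We say that $v\in\pi_V^B\MU_B$ \emph{represents} $(V,k)$ if it is invariant at $(B,n)$ with value $v_n^k$. Products of classes represent sums in $\cM$.

The group $\cM$ has a basis indexed by $B^*$, namely
\[
\delta_1=\big((p^n-1)\C,\,1\big),\qquad \delta_\chi=(-\chi,0)\quad(\chi\neq1).
\]
These elements are represented by $v_n$ and $a_\chi$.

Let $\cU\subset\cM$ be generated by the differences $\delta_{\chi^j}-\delta_\chi$, for $\chi\neq1$ and $j>0$ prime to $p$. Such a difference is represented by the $j$th power map $S^\chi\to S^{\chi^j}$, whose value at every point is $1$ or $j$. The negative of such a difference is again of this form. So every element of $\cU$ is represented by a class with nonzero value at every point.

The group $\cM/\cU$ has a basis $\delta_\Gamma$, indexed by the cyclic subgroups $\Gamma\leq B^*$. Define
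\[
\zeta_\chi=\delta_\chi-p^n\sum_{\psi\neq1,\ \psi^p=\chi}\delta_\psi.
\]
Its image $\zeta_\Gamma$ in $\cM/\cU$ depends only on $\Gamma=\langle\chi\rangle$. The $\zeta_\Gamma$ form a second basis, by triangularity. If $\Gamma'\neq1$ is cyclic and $(\Gamma')^p=\Gamma$, then the coefficient of $\delta_{\Gamma'}$ in $\zeta_\Gamma$ is $-(p-1)p^n$ for $\Gamma=1$ and is $-p^{n+1}$ otherwise. Comparing coefficients with Notation~\ref{notn:ell}, we find
\begin{equation}\label{eq:coordinates}
(V,k)\equiv\sum_\Gamma\ell_\Gamma(V,k)\,\zeta_\Gamma\pmod{\cU}.
\end{equation}

\subsection{Representing the basis}

\begin{prop}\label{prop:z}
Each $\zeta_\chi$ is represented by a class $z_\chi$. For a cyclic subgroup $\Gamma\leq B^*$, the value of $z_\chi$ at $(B_\Gamma,n+1)$ is zero if and only if $\chi$ generates $\Gamma$.
\end{prop}

\begin{proof}
Write $\eu(-)$ for Euler classes in integer degrees. Thus $\eu(\chi)=a_\chi\theta_\chi$, where the Thom class $\theta_\chi$ is a unit. For $B'\le B$, the element $\Phi^{B'}\theta_\chi$ is $1$ if $\chi$ is trivial on $B'$, and is $\Phi^{B'}\eu(\chi)$ otherwise.

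\emph{Step 1: a division with remainder.} Let $\tau$ be the tautological character of the circle $\T$, and let
\[
W=\bigoplus_{\kappa\in B^*,\ \kappa^p=1}p^n\kappa.
\]
The Gysin sequence of the $(B\times\T)$-representation $W\otimes\tau$ contains the exact sequence
\[
\MU^*_{B\times\T}\xrightarrow{\ \eu(W\otimes\tau)\ }\MU^*_{B\times\T}\longrightarrow\MU_B^*(\mathbb P(W)).
\]
Choose a complete flag of subrepresentations $0=W_0\subset W_1\subset\dots\subset W$. The last term is free over $\MU_B^*$ on the classes $\eu(W_j\otimes\tau)$ with $W_j\neq W$ \cite{CGK}. Hence
\begin{equation}\label{eq:division}
\eu(\tau^p)=q\cdot\eu(W\otimes\tau)+\sum_jc_j\eu(W_j\otimes\tau)
\end{equation}
for homogeneous classes $q\in\MU^*_{B\times\T}$ and $c_j\in\MU_B^*$.

We claim that $\Phi^Bc_j=0$ in $D(B,n)$. Inverting the Euler classes of the nontrivial characters of $B$ turns $\MU_B^*(\mathbb P(W))$ into the $\Phi^B\MU_B$-cohomology of $\mathbb P(W)^B$. This fixed space is a disjoint union of copies of $\mathbb{CP}^{p^n-1}$, one for each $\kappa$. On the copy indexed by $\kappa$, the line bundle associated to $\kappa\tau$ has trivial $B$-action, and its Euler class $\xi$ satisfies $\xi^{p^n}=0$. Since $\tau^p=(\kappa\tau)^p$, the class $\eu(\tau^p)$ restricts to $[p](\xi)$, which is zero modulo $I_n$. The $\Phi^Bc_j$ are the coordinates of $\eu(\tau^p)$ in a basis, so the claim follows. By Lemma~\ref{lem:rigid}(3), we also have $\Phi^{B'}c_j=0$ in $D(B',n')$ for every $(B',n')\in\cl(B,n)$ of finite height.

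\emph{Step 2: expansion at a character.} For $\psi\in B^*$, let $q_\psi\in\MU_B^*$ be the restriction of $q$ along $(\mathrm{id},\psi)\colon B\to B\times\T$. Let $(B',n')$ be as in Step 1. Pull \eqref{eq:division} back along the homomorphism
\[
B'\times\T\to B\times\T,\qquad (g,w)\mapsto(g,\psi(g)w),
\]
and apply the ring maps
\[
\MU^*_{B'\times\T}\longrightarrow\MU^*_{B'}(\mathbb{CP}^\infty)=\MU^*_{B'}[[\xi]]\longrightarrow D(B',n')[[\xi]].
\]
The remainder terms vanish, and we obtain
\begin{equation}\label{eq:expansion}
\eu(\psi^p\tau^p)=\big(\Phi^{B'}q_\psi+O(\xi)\big)\prod_{\kappa^p=1}\eu(\kappa\psi\tau)^{p^n}
\quad\text{in }D(B',n')[[\xi]].
\end{equation}
If a character $\varphi$ is trivial on $B'$, then $\eu(\varphi\tau^j)=[j](\xi)$ in this ring. Otherwise the constant term of $\eu(\varphi\tau^j)$ is the unit $\Phi^{B'}\eu(\varphi)$.

\emph{Step 3: the classes $z_\chi$.} Define
\[
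z_\chi=
\begin{cases}
a_\chi & \text{if $\chi$ is not a $p$th power,}\\[2pt]
q_\psi\,\theta_\chi^{-1}\prod_{\kappa^p=1}\theta_{\kappa\psi}^{p^n} & \text{if $\chi=\psi^p\neq1$, for one choice of $\psi$,}\\[2pt]
q_1\prod_{\kappa^p=1,\ \kappa\neq1}\theta_\kappa^{p^n} & \text{if }\chi=1.
\end{cases}
\]
Take $(B',n')=(B,n)$ in \eqref{eq:expansion}. In the second case, the constant terms give $\Phi^Bz_\chi=1$ in $D(B,n)$. In the third case, the coefficients of $\xi^{p^n}$ give $\Phi^Bz_1=v_n$. So $z_\chi$ represents $\zeta_\chi$ in all cases.

\emph{Step 4: their zeros.} The class $a_\chi$ has value zero at $(B_\Gamma,n+1)$ exactly when $\chi\in\Gamma$. If $\chi$ is not a $p$th power, this means that $\chi$ generates $\Gamma$.

Now let $\chi=\psi^p$, with $\psi=1$ if $\chi=1$. Take $(B',n')=(B_\Gamma,n+1)$ in \eqref{eq:expansion}, and compare orders of vanishing in $\xi$. The left side has order $p^{n+1}$ if $\chi\in\Gamma$, and order $0$ otherwise. The product has order $p^n\nu$, where $\nu$ is the number of $p$th roots of $\chi$ in $\Gamma$. The value of $z_\chi$ is nonzero exactly when these orders agree. If $\chi\notin\Gamma$, then $\nu=0$. If $\chi\in\Gamma$ is not a generator, then $\nu=p$. If $\chi$ generates $\Gamma$, then $\nu\leq1$. So the orders differ in the last case only.
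\end{proof}

\begin{prop}\label{prop:exist}
Condition \textup{(ii)} of Theorem~\ref{main1} implies condition \textup{(iii)}, with a symbol which is nonzero at $(B_\Gamma,n+1)$ if and only if $\ell_\Gamma=0$.
\end{prop}

\begin{proof}
Choose a generator $\chi$ of each $\Gamma$, and put $z_\Gamma=z_\chi$. By \eqref{eq:coordinates}, the pair $(V|_B,k)$ is represented by a class
\[
u\prod_\Gamma z_\Gamma^{\ell_\Gamma},
\]
where $u$ has nonzero value everywhere. By Proposition~\ref{prop:z}, its value at $(B_\Gamma,n+1)$ is nonzero exactly when $\ell_\Gamma=0$.

This class lifts to some $v\in\pi_V^A\MU_A$. To see this, embed $A$ in a torus $T$. Then $T/B$ is a product of unit circles of characters. Evenness and the Gysin sequences show that $\MU_T^*\to\MU_B^*$ is onto, and hence so is $\MU_A^*\to\MU_B^*$. Thom isomorphisms extend this to degree $V$.

Let $Y$ be a finite $A$-spectrum with support $\cl(B,n)$. By Theorem~\ref{thm:realize}, the spectrum $X_v\sma Y$ with the self-map $f_v\sma1$ has the required properties.
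\end{proof}

\begin{proof}[Proof of Theorem~\ref{main4}]
Take the class $z_1$ for the point $(A,n)$. Its degree is $p^n\rho-\C$. Let $B'\leq A$ and $n'=n+\rk(A/B')$. Exactly $p^{n'-n}$ characters of $A$ are trivial on $B'$. So the coefficients of $\xi^{p^{n'}}$ in \eqref{eq:expansion}, with $\psi=1$, give $\Phi^{B'}z_1=v_{n'}$ in $D(B',n')$. Thus $z_1$ has value $v_{n'}$ at $(B',n')$, and value zero at $(B',n'')$ for $n''>n'$. Take $X=X_{z_1}\sma Y$ and $f=f_{z_1}\sma 1$, where $\supp Y=\cl(A,n)$.
\end{proof}

\section{Nonexistence of other periodicities}\label{sec:nonexist}

It is observed in \cite{BGL} that a self-map cannot exist if its cofiber would have a forbidden type. We apply this idea to the difference between a given self-map and one constructed above.

\begin{prop}\label{prop:nonexist}
Condition \textup{(i)} of Theorem~\ref{main1} implies condition \textup{(ii)}.
\end{prop}

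\begin{proof}
Restrict to $B$, and let $g$ be the given self-map of $X$. Write $\ell_\Gamma=\ell_\Gamma^+-\ell_\Gamma^-$, where $\ell^\pm_\Gamma=\max(\pm\ell_\Gamma,0)$. By \eqref{eq:coordinates} there is a class $u$, with nonzero value everywhere, such that the classes
\[
w^+=u\prod_\Gamma z_\Gamma^{\ell_\Gamma^+},\qquad w^-=\prod_\Gamma z_\Gamma^{\ell_\Gamma^-}
\]
represent elements of $\cM$ with difference $(V|_B,k)$. The two terms of
\[
h=g\sma f_{w^-}\sma1-1\sma1\sma f_{w^+}
\]
are self-maps of $X\sma X_{w^-}\sma X_{w^+}$ of the same degree. They act by the same scalar on its homology at $(B,n)$, which is nonzero. So $h$ is not an isomorphism at $(B,n)$.

Suppose that $\ell_\Gamma<0$. By Proposition~\ref{prop:z}, at the point $(B_\Gamma,n+1)$ the class $w^-$ has value zero and $w^+$ has nonzero value. So $h$ is an isomorphism at that point. This contradicts Lemma~\ref{lem:rigid}(1).
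\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Clearly (iii) implies (i). The symbol is unique by Lemma~\ref{lem:rigid}(2). The rest is Propositions~\ref{prop:exist} and~\ref{prop:nonexist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Put $d=\gcd(m,p-1)$. The set $S$ is a finite union of sets $\cl(x)$, with $x=(B,n)$ and $n<\infty$. It is enough to realize $\lambda^d$ on each of these and take the wedge.

If $\lambda(x)=0$, then $\lambda^m$ vanishes on $\cl(x)$ by Lemma~\ref{lem:rigid}(2). In this case we use the zero map.

Otherwise $\lambda(x)=cv_n^k$, with $c\in\Z_{(p)}^\times$ and $\dim V^B=k(p^n-1)$. Multiplying the given self-map by $c^{-m}$ shows that $(mV,mk)$ satisfies condition (i) of Theorem~\ref{main1}. The functions $\ell_\Gamma$ are linear, so $(V,k)$ satisfies condition (ii). Hence a finite spectrum with support $\cl(x)$ has a scalar self-map $f$ of degree $V$ whose symbol $\mu$ satisfies $\mu(x)=\lambda(x)$.

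By Lemma~\ref{lem:rigid}(2), we have $\mu^m=\lambda^m$ on $\cl(x)$. A point $y\neq x$ of $\cl(x)$ has positive height, and $\mu(y)$ and $\lambda(y)$ have the same degree. So they are both zero, or their ratio is an $m$th root of unity in $\F_p$. Thus $\mu^d=\lambda^d$ on $\cl(x)$, and $f^d$ is the required map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
The degree of a $v_{(n,m)}$-self-map of mixed periodicity $(i,j)$ has underlying real dimension $2i(2^n-1)$ and fixed real dimension $2j(2^m-1)$. So it is a virtual complex representation $V$, determined by these numbers. At the point $(\Ctwo,m)$, with $k=j$, the trivial subgroup of $\Ctwo^*$ gives the number $j>0$. The whole group gives
\[
\ell=j(2^{m+1}-1)-i(2^n-1).
\]
Condition (a) says that $n=m+1$ and $\ell=0$. Condition (b) says that $n\leq m$ and $\ell>0$.

If $\ell\geq0$, Theorem~\ref{main1} gives a spectrum $X'$ of type $(m+1,m)$ with a scalar self-map $f'$ of degree $V$ and symbol $v_m^j$ at $(\Ctwo,m)$. Its symbol $\mu$ at $(e,m+1)$ is nonzero exactly when $\ell=0$, and then $\mu=v_{m+1}^j$ for degree reasons. We also note a general consequence of the case $\Gamma=1$ of Theorem~\ref{main1} and Lemma~\ref{lem:rigid}(2). A symbol which is a positive power of $v_{n'}$ at a point $(B,n')$ is zero at all points $(B,n'')$ with $n''>n'$.

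In case (a), the pair $(X',f')$ is therefore as required. In case (b), apply Theorem~\ref{main1} at $(e,n)$ with $k=i$. This gives a spectrum $X''$ with support $\cl(e,n)$, and a scalar self-map $f''$ of degree $V$ with symbol $v_n^i$ at $(e,n)$. Then $X'\vee X''$ has type $(n,m)$, and $f'\vee f''$ has mixed periodicity $(i,j)$.

Conversely, let $g$ be a $v_{(n,m)}$-self-map of mixed periodicity $(i,j)$ on a spectrum $X$ of type $(n,m)$. Theorem~\ref{main1} gives $\ell\geq0$. The self-map $g\sma1-1\sma f'$ of $X\sma X'$ is not an isomorphism at $(\Ctwo,m)$. By Lemma~\ref{lem:rigid}(1), it is not an isomorphism at $(e,m+1)$. So $\mu$ is an eigenvalue of $g$ on $K(m+1)_*\Phi^eX$. If $n=m+1$, then $g$ is invertible there, so $\mu\neq0$ and $\ell=0$. If $n\leq m$, then $g$ is nilpotent there, so $\mu=0$ and $\ell>0$.
\end{proof}

\end{document}
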